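\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\K}{\mathcal{K}}
\renewcommand{\O}{\mathcal{O}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\fA}{\mathfrak{A}}
\newcommand{\fB}{\mathfrak{B}}
\newcommand{\fI}{\mathfrak{I}}
\newcommand{\fJ}{\mathfrak{J}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\rC}{\mathrm{C}}
\newcommand{\cenv}{\mathrm{C}^*_{\mathrm{e}}}
\newcommand{\Erg}{E^0_{\mathrm{rg}}}
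\newcommand{\ol}{\overline}
\newcommand{\ep}{\varepsilon}
\renewcommand{\phi}{\varphi}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\her}{\operatorname{her}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Hom}{\operatorname{Hom}}

\begin{document}

\title[A dichotomy for C*-envelopes]{A dichotomy for simple C*-envelopes\\ in multivariable dynamics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that if the C*-envelope of the tensor algebra of a multivariable dynamical system is simple, then it is purely infinite or stably finite, and we give a dynamical condition that decides which. The space may be non-compact and infinite dimensional, and the result holds for all topological graphs. Simplicity is essential: a C*-envelope can be traceless without being even weakly purely infinite. A twisted version of this example gives a negative answer to the Global Glimm Problem.
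\end{abstract}

\maketitle

\section{Introduction}

Let $\sigma_1,\dots,\sigma_n$ be proper continuous self-maps of a locally compact Hausdorff space $X$. Davidson and Katsoulis \cite{DK} encode the system $(X,\sigma)$ in its tensor algebra $\A(X,\sigma)$. For compact $X$ and $n\ge2$, Davidson and Roydor \cite{DR} proved that the C*-envelope $\cenv(\A(X,\sigma))$ is simple exactly when the system is minimal, and they asked about the non-compact case. The envelope is the C*-algebra $\O(E)$ of a topological graph, so a criterion for simplicity can be read off from work of Katsura \cite{Ka3}. Our concern is the kind of simple algebra that one gets. We prove that in the theorem of Davidson and Roydor it is always purely infinite. More generally, Theorem~\ref{T:main} shows that every simple topological graph algebra is either purely infinite or has a trace. The first alternative holds precisely when the vertices with dense forward orbit form an open set, and some vertex emits two edges into this set.

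Katsura \cite{Ka4} showed that minimal contracting graphs have purely infinite algebras. He left open the converse, and also whether a single contracting open set suffices \cite[Remarks 2.6 and 2.8]{Ka4}. Both statements follow from our theorem, the converse with one trivial exception. Carlsen and Thomsen \cite{CT} obtained the dichotomy for surjective local homeomorphisms of finite dimensional compact metric spaces. Geffen, Hua and Kranz \cite{GHK} recently recovered this by establishing dynamical comparison, and asked whether their results hold in infinite dimensions. We show that pure infiniteness does; we do not address dynamical comparison. For totally disconnected graphs, see \cite{Li,RS}. Kwa\'sniewski, Meyer and Prasad \cite{KMP} prove a dichotomy for \'etale groupoids under a regularity hypothesis on the type semigroup. Some hypothesis is needed there, because R\o rdam's simple algebra with a finite and an infinite projection \cite{Ro1} has a groupoid model \cite{KM}. We avoid dimension theory by constructing paths which record their own length, in the manner of marker codes in symbolic dynamics.

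It is natural to hope that simplicity can be removed too, so that a C*-envelope is purely infinite whenever it has no non-trivial trace. In the last section we show that this is false (Theorem~\ref{T:nonsimple}). The example is locally purely infinite in the sense of Blanchard and Kirchberg \cite{BK}, but not weakly purely infinite. By contrast, weak, ordinary and strong pure infiniteness are shown in \cite{OAI} to coincide for exact algebras. The construction draws on R\o rdam's purely infinite AH algebra \cite{Ro2} and on Villadsen's Euler class obstructions \cite{V1,V2}.

The same spaces settle another question. The Global Glimm Problem (see \cite{KR2,TV} and \cite[Problem LXXIII]{STW}) asks whether a C*-algebra with no non-zero elementary subquotients must contain almost full square zero elements in each hereditary subalgebra. Twisting our example by line bundles yields a counterexample (Theorem~\ref{T:Glimm}).

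\section{Preliminaries}

A \emph{topological graph} $E=(E^0,E^1,d,r)$ consists of locally compact Hausdorff spaces $E^0$ and $E^1$, a local homeomorphism $d:E^1\to E^0$ and a continuous map $r:E^1\to E^0$. We follow the conventions of \cite{Ka4}. A path $\mu=e_1\cdots e_k$ satisfies $d(e_j)=r(e_{j+1})$. It has length $|\mu|=k$ and runs \emph{from} $d(\mu)=d(e_k)$ \emph{to} $r(\mu)=r(e_1)$. Vertices are paths of length $0$. The paths of length $k$ form a space $E^k$, and $d$ is a local homeomorphism on $E^*=\bigsqcup_{k\ge0}E^k$. The forward orbit of $v$ is $\O^+(v)=\{r(\mu):d(\mu)=v\}$.

A vertex is \emph{regular} if it has a neighbourhood $W\subset r(E^1)$ with $r^{-1}(W)$ compact, and \emph{singular} otherwise. The regular vertices form an open set $\Erg$. A \emph{negative orbit} is a sequence of vertices $v_0,v_1,\dots$, with a choice of edge from each $v_{j+1}$ to $v_j$, which is infinite or stops at a singular vertex. The graph is \emph{minimal} if $\bigcup_j\O^+(v_j)$ is dense for every negative orbit. It is \emph{generated by a loop} if $E^0$ is discrete and all negative orbits are infinite and eventually repeat the same loop.

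The Toeplitz algebra $\T(E)$ is generated by $\rC_0(E^0)$ and elements $t(\eta)$ for $\eta\in\rC_c(E^1)$; see \cite{Ka1}. These have degrees $0$ and $1$ for the gauge action. For each vertex $v$, there is a Fock representation $\pi_v$ on the Hilbert space with orthonormal basis $\{\xi_\mu:d(\mu)=v\}$, given by
\[
 \pi_v(f)\xi_\mu=f(r(\mu))\xi_\mu,\qquad
 \pi_v(t(\eta))\xi_\mu=\sum_{d(e)=r(\mu)}\eta(e)\xi_{e\mu}.
\]
We have $\O(E)=\T(E)/\fI$, where $\fI$ is generated by the differences $q_g$, for $g\in\rC_c(\Erg)$, of the two sides of the Cuntz--Pimsner covariance relation. The operator $\pi_v(q_g)$ is $g(v)$ times the projection onto $\xi_v$.

Call a set of paths \emph{prefix free} if it never contains both $\mu$ and $\mu\mu'$ with $|\mu'|\ge1$. A non-empty open set $V\subset E^0$ with compact closure is \emph{contracting} if there is an open prefix free set $\C\subset E^1\cup\dots\cup E^k$, for some $k$, with $r(\C)\subset V$ and $\ol V\subsetneq d(\C)$. The graph is \emph{contracting} if there is a vertex with dense forward orbit, each neighbourhood of which contains a contracting set. We need the following results of Katsura, which are \cite[Theorem 8.12]{Ka3} and \cite[Theorem A and Lemma 1.12]{Ka4}.

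\begin{theorem}[Katsura]\label{T:Katsura}
Let $E$ be a topological graph.
\begin{enumerate}[\upshape(i)]
\item $\O(E)$ is simple if and only if $E$ is minimal and not generated by a loop.
\item If $E$ is minimal and contracting, then $\O(E)$ is simple and purely infinite.
\item Suppose that $\O(E)$ is simple and $\O^+(v)$ is dense. For each non-zero positive $x\in\O(E)$, there are $a\in\O(E)$ and $f\in\rC_0(E^0)$ with $f=1$ near $v$ and $\|a^*xa-f\|<1/2$.
\end{enumerate}
\end{theorem}

The graph of a system $(X,\sigma)$ is given by
\[ E^0=X,\quad E^1=X\times\{1,\dots,n\},\quad d(x,i)=x,\quad r(x,i)=\sigma_i(x). \]
By \cite{DK,KK}, $\cenv(\A(X,\sigma))\simeq\O(E)$. For a word $w=i_1\dots i_k$ in the free semigroup $\mathbb F_n^+$, put $\sigma_w=\sigma_{i_1}\circ\dots\circ\sigma_{i_k}$.

\begin{definition}
Let $P=\{v\in E^0:\O^+(v)\text{ is dense}\}$. We say that $E$ is \emph{branching} if $P$ is open and there are distinct edges $a$ and $b$ with $d(a)=d(b)$ and $r(a),r(b)\in P$.
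\end{definition}

Observe that a path which ends in $P$ has all of its vertices in $P$.

\section{The branching case}

Given a compact set $K\subset P$ and a non-empty open set $V$, it is easy to find an open set of paths leading from all points of $K$ into $V$. The difficulty is to make it prefix free. We use the choice between $a$ and $b$ to place two marks on each path, at a distance which determines the length of the path. A mark is recognized as a strict maximum of a continuous function, and this is an open condition.

\begin{proposition}\label{P:code}
Let $E$ be a branching graph, let $K\subset P$ be compact, and let $V\subset E^0$ be open and non-empty. Then there is an open prefix free set $\C$ of paths of bounded positive length such that $r(\C)\subset V$ and $K\subset d(\C)$.
\end{proposition}

\begin{proof}
Choose disjoint open neighbourhoods $A$ of $a$ and $B$ of $b$ so that $d(A)\subset d(B)$ and $r(A\cup B)$ lies in a compact subset of $P$. After shrinking $A$, we have $A=\{\phi>0\}$ for a continuous function $\phi\ge0$ on $E^1$. Enlarge $K$ so that it contains $r(A\cup B)$. Since $K\subset P$ is compact and $d$ is open on $E^*$, there is an integer $c\ge1$ such that every $v\in K$ has a path of length less than $c$ to $d(A)$, and also one to $V$.

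A shortest path from $v$ to $d(A)$ uses no edge of $A$. It can be continued by an edge of $A$ or by an edge of $B$, as we please. Either way, we return to $K$ after at most $c$ edges. Given $t\ge1$, repeat this until the total length first reaches at least $t$, choosing $B$ at every stage except possibly the last. We conclude that from each $v\in K$ there are two kinds of path to $K$ with length in $[t,t+c)$. An \emph{unmarked} path has no edge in $A$. A \emph{marked} path has its leftmost edge in $A$, and no other.

Set $T=c(c+3)$. Let $\C$ consist of the paths $\mu=e_1\cdots e_\ell$ with $r(\mu)\in V$ for which there are integers $i\in[c,3c]$ and $q\in[3c,T)$ such that
\begin{align}
 \ell&=i+q+T+\lfloor q/c\rfloor-4, \label{E:length}\\
 \phi(e_i)&>\phi(e_k)\quad\text{for } c\le k\le 3c,\ k\ne i, \label{E:first}\\
 \phi(e_{i+q})&>\phi(e_k)\quad\text{for } i<k\le i+T,\ k\ne i+q. \label{E:second}
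\end{align}
These conditions make sense because \eqref{E:length} gives $\ell\ge i+T>3c$. The set $\C$ is open, and its paths have bounded length.

Suppose that $\mu$ and $\mu\mu'$ both belong to $\C$. They have the same first $3c$ edges, so by \eqref{E:first} they have the same $i$. They have the same first $i+T$ edges, so by \eqref{E:second} they have the same $q$. By \eqref{E:length} they have the same length. Thus $\C$ is prefix free.

Now let $v\in K$. Starting at $v$, follow in succession
\begin{itemize}
\item a marked path $\alpha$ of length $p\in[T,T+c)$;
\item a marked path $\beta$ of length $q\in[(p-T+3)c,(p-T+4)c)$;
\item an unmarked path $\gamma$ with length in $[c,2c)$;
\item a path $\delta$ of length less than $c$ ending in $V$.
\end{itemize}
Let $\mu=\delta\gamma\beta\alpha=e_1\cdots e_\ell$ and $i=|\delta\gamma|+1$. Then $c<i<3c$, $3c\le q<T$ and $p=T+\lfloor q/c\rfloor-3$. Since $\ell=i-1+q+p$, we obtain \eqref{E:length}. The only indices $k\ge c$ with $\phi(e_k)>0$ are $i$ and $i+q$, and $i+q>3c$. This gives \eqref{E:first} and \eqref{E:second}. Hence $\mu\in\C$ and $v\in d(\C)$.
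\end{proof}

\section{The non-branching case: constructing a trace}

In this section $E$ is minimal. We obtain a trace as a limit of normalized orbit sums, following the pattern of Patterson's construction of conformal measures \cite{Pat}. For $v\in E^0$ and $\frac12\le\lambda\le1$, define a measure on $E^0$, possibly infinite, by
\[ \nu_{v,\lambda}=\sum_{d(\mu)=v}\lambda^{|\mu|}\delta_{r(\mu)} .\]

\begin{lemma}\label{L:Harnack}
Let $K\subset E^0$ be compact and let $U\subset E^0$ be open and non-empty. There is a constant $C$ such that
\[ \nu_{v,\lambda}(K)\le C\big(1+\nu_{v,\lambda}(U)\big)\quad\text{for all } v \text{ and } \lambda.\]
\end{lemma}

\begin{proof}
Call a set \emph{good} if it satisfies such an estimate, and let $\Omega$ be the union of the good open sets. Then $U\subset\Omega$, and compact subsets of $\Omega$ are good. We show that $\Omega=E^0$. Write $\nu=\nu_{v,\lambda}$.

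If $W$ is open and good, then so is $d(r^{-1}(W))$. Indeed, each path ending in the latter set extends by one edge to a path ending in $W$, so $\nu(d(r^{-1}(W)))\le2\nu(W)$. Hence the forward orbit of a vertex outside $\Omega$ misses $\Omega$.

Suppose that $w$ is regular and $d(r^{-1}(w))\subset\Omega$. Then $w$ has a compact neighbourhood $W$ such that $r^{-1}(W)$ is compact and $L=d(r^{-1}(W))\subset\Omega$. For some $N$, the map $d$ is at most $N$-to-one on $r^{-1}(W)$. Deleting the leftmost edge of each non-trivial path ending in $W$ gives $\nu(W)\le1+N\nu(L)$. So $w\in\Omega$.

Thus every regular vertex outside $\Omega$ receives an edge from outside $\Omega$. If $\Omega\ne E^0$, there is therefore a negative orbit $(v_j)$ outside $\Omega$. Then $\bigcup_j\O^+(v_j)$ misses $U$, contrary to minimality.
\end{proof}

Fix $f\in\rC_c(E^0)$ with $f\ge0$ and $\|f\|=1$.

\begin{lemma}\label{L:net}
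If $E$ is not branching, there is a net $(v_j,\lambda_j)$ with $\lambda_j\to1$ such that the numbers $c_j=\nu_{v_j,\lambda_j}(f)$ lie in $[1,\infty)$ and
\[ g(v_j)/c_j\to0\quad\text{for all } g\in\rC_c(\Erg).\]
\end{lemma}

\begin{proof}
The last condition is automatic if $c_j\to\infty$. Let $G(v)=\nu_{v,1}(f)$. This function is lower semicontinuous, since $d$ is a local homeomorphism on $E^*$. Also $G(v)\ge G(w)$ whenever $w\in\O^+(v)$. Let $Q=\{G=\infty\}$. By Lemma~\ref{L:Harnack}, $Q\subset P$. There are three cases.

Suppose first that $Q$ is empty. Take a negative orbit $(v_j)$ with $f(v_0)=1$, and let $\lambda_j=1$. Then $1\le c_0\le c_1\le\cdots$. If the orbit stops at a singular vertex, use the constant net at that vertex. If it is infinite and $c_j\to\infty$, we are done. Otherwise, for each compact set $K$, Lemma~\ref{L:Harnack} shows that
\[ \#\{i\le j:v_i\in K\}\le\nu_{v_j,1}(K) \]
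is bounded in $j$. So $g(v_j)=0$ eventually.

Next suppose that $Q$ is not open. Take a net $v_j\notin Q$ converging to a point of $Q$, and let $\lambda_j=1$. Then $c_j$ is finite, and $c_j\to\infty$ by lower semicontinuity.

Finally, suppose that $Q$ is open and non-empty. Every vertex of $P$ has a path into $Q$, so $P=Q$. As $E$ is not branching, no vertex emits two edges into $P$. Fix $v\in P$. There is at most one path of each length from $v$ to $P$, whence $\nu_{v,\lambda}(P)\le(1-\lambda)^{-1}$. By Lemma~\ref{L:Harnack}, $\nu_{v,\lambda}(f)$ is finite for $\lambda<1$. It increases to $G(v)=\infty$ as $\lambda\uparrow1$. So take $v_j=v$ and $\lambda_j\uparrow1$.
\end{proof}

\begin{proposition}\label{P:trace}
If $\O(E)$ is simple and $E$ is not branching, then $\O(E)$ has a non-zero densely defined lower semicontinuous trace.
\end{proposition}

\begin{proof}
Take the net of Lemma~\ref{L:net}, and let $\Delta_j\xi_\mu=\lambda_j^{|\mu|}\xi_\mu$. On $\fB=\ol{f\T(E)f}$, define
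\[ \omega_j(b)=c_j^{-1}\Tr\big(\Delta_j\pi_{v_j}(b)\big). \]
The operators $\pi_{v_j}(b)$ are supported on the span of the $\xi_\mu$ with $r(\mu)\in\supp f$. So $\omega_j$ is a positive functional of norm at most $\nu_{v_j,\lambda_j}(\supp f)/c_j$. These norms are uniformly bounded, by Lemma~\ref{L:Harnack} with $U=\{f>1/2\}$. Let $\omega$ be a weak-$*$ cluster point. Then $\omega(f)=1$.

The algebra $\fB$ is gauge invariant, so it is densely spanned by homogeneous elements. If $b\in\fB$ has degree $k$, then $\Delta_j\pi_{v_j}(b)=\lambda_j^k\pi_{v_j}(b)\Delta_j$. Hence $\omega_j(bb')=\lambda_j^k\omega_j(b'b)$ for $b'\in\fB$. Since $\lambda_j\to1$, $\omega$ is a trace.

The ideal $\fB\cap\fI$ is densely spanned by the elements $fxq_gyf$ with $x,y\in\T(E)$ and $g\in\rC_c(\Erg)$. Their images under $\pi_{v_j}$ have rank at most one, and so
\[ |\omega_j(fxq_gyf)|\le\|x\|\,\|y\|\,|g(v_j)|/c_j\to0. \]
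Thus $\omega$ induces a non-zero bounded trace on $\ol{f\O(E)f}$. This is a full hereditary subalgebra of $\O(E)$, so the trace extends to a densely defined lower semicontinuous trace on $\O(E)$; see \cite{CZ}.
\end{proof}

\section{Simplicity and pure infiniteness}

Combining the two cases gives the main theorem.

\begin{theorem}\label{T:main}
Let $E$ be a topological graph such that $\O(E)$ is simple. The following are equivalent:
\begin{enumerate}[\upshape(1)]
\item $\O(E)$ is purely infinite.
\item $\O(E)\otimes\K$ contains an infinite projection.
\item $\O(E)$ has no non-zero densely defined lower semicontinuous trace.
\item $E$ is branching.
\end{enumerate}
Unless $P$ is a single point, they are also equivalent to
\begin{enumerate}[\upshape(1)]
\setcounter{enumi}{4}
\item $E$ is contracting.
\end{enumerate}
In particular, $\O(E)$ is either purely infinite or stably finite.
\end{theorem}

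\begin{proof}
Clearly (1) implies (2). A trace as in (3) extends to $\O(E)\otimes\K$, where it is finite on projections and faithful by simplicity. So (2) implies (3). Proposition~\ref{P:trace} shows that (3) implies (4), and Theorem~\ref{T:Katsura} shows that (5) implies (1).

Assume (4), and suppose that $P$ contains distinct points $v$ and $w$. Any neighbourhood of $v$ contains a non-empty open set $V$ with compact closure in $P\setminus\{w\}$. Proposition~\ref{P:code}, applied to $K=\ol V\cup\{w\}$, shows that $V$ is contracting. So (5) holds.

It remains to deduce (1) from (4) when $P=\{v\}$. Then $v$ is isolated, and $a$ and $b$ are isolated loops at $v$. The characteristic function $p$ of $\{v\}$ is a projection. The two loops give partial isometries with initial projection $p$ and orthogonal ranges under $p$, so $p$ is infinite. For non-zero positive $x\in\O(E)$, Theorem~\ref{T:Katsura}(iii) provides $y$ with $\|py^*xyp-p\|<1/2$. Hence $\ol{x\O(E)x}$ contains a projection equivalent to $p$.
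\end{proof}

\begin{remark}
The exception in (5) comes only from the strict inclusion in the definition of a contracting set, which already fails for the one-vertex graph of $\O_2$. By \cite[Lemma 2.5]{Ka4}, a minimal graph with one contracting open set has a simple algebra containing an infinite projection. We now see that this algebra is purely infinite.
\end{remark}

Here is the result in terms of $(X,\sigma)$. A \emph{backward chain} is a sequence $x_0,x_1,\dots$, together with indices $i_k$ such that $x_k=\sigma_{i_k}(x_{k+1})$, which is infinite or stops in the closure of $X\setminus\bigcup_i\sigma_i(X)$. This closure is the set of singular vertices, because the maps are proper. So part (i) below is Katsura's criterion, and part (ii) is Theorem~\ref{T:main}.

\begin{corollary}\label{C:systems}
Let $(X,\sigma)$ be a multivariable dynamical system.
\begin{enumerate}[\upshape(i)]
\item $\cenv(\A(X,\sigma))$ is simple if and only if $\bigcup_k\O^+(x_k)$ is dense for every backward chain, and it is not the case that $X$ is discrete and all backward chains eventually repeat the same cycle.
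\item Suppose that it is simple. It is purely infinite if the set $P$ of points with dense orbit is open and $\sigma_i^{-1}(P)\cap\sigma_j^{-1}(P)\ne\emptyset$ for some $i\ne j$. Otherwise it has a faithful densely defined lower semicontinuous trace, and is stably finite.
\end{enumerate}
\end{corollary}

\begin{corollary}\label{C:compact}
Suppose that $E^1$ is compact and that $d$ is surjective but not injective. The following are equivalent:
\begin{enumerate}[\upshape(1)]
\item $\O(E)$ is simple.
\item $E$ is minimal.
\item Every forward orbit is dense.
\item $\O(E)$ is simple and purely infinite.
\end{enumerate}
In particular, if $X$ is compact and $n\ge2$, then $(X,\sigma)$ is minimal if and only if $\cenv(\A(X,\sigma))$ is simple and purely infinite.
\end{corollary}

\begin{proof}
We know that (4) implies (1) and that (1) implies (2). Assume (2), and let $F=\ol{\O^+(v)}$. Since $d$ is open, $F$ contains the forward orbit of each of its points. Since $d$ is surjective, there are arbitrarily long paths with all vertices in $F$. By compactness, $F$ contains an infinite negative orbit. So $F=E^0$, which is (3).

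Assume (3). Then $E$ is minimal and branching. If $E^0$ is discrete, then $E$ is a strongly connected finite graph in which some vertex emits two edges. It has a negative orbit which is not eventually periodic. So $E$ is not generated by a loop, and (4) follows from Theorems \ref{T:Katsura}(i) and~\ref{T:main}.
\end{proof}

Let $\tau$ be a local homeomorphism of a compact Hausdorff space $X$ onto itself. The graph $(X,X,\tau,\mathrm{id})$ has the groupoid algebra $\rC^*(X,\tau)$ as its C*-algebra \cite{DKM}. Hence this algebra is purely infinite whenever the groupoid is minimal and $\tau$ is not injective. This is \cite[Corollary C]{GHK} without the hypothesis on dimension.

\begin{example}
Openness of $P$ cannot be omitted from the definition of branching. Let $E^0=\{0,1,2,\dots,\infty\}$ be a convergent sequence. For each finite $j$, take a copy of $\{j+1,\dots,\infty\}$ with $r\equiv j$. Also take two copies of $\{1,\dots,\infty\}$ with $r(k)=k-1$ and $r(\infty)=\infty$. Let $E^1$ be the disjoint union of these sets, with $d$ the inclusion on each.

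Then $\O^+(k)=\{0,\dots,k\}$ and $\O^+(\infty)=E^0$. The finite vertices are regular, so a negative orbit contains $\infty$ or increases without bound. Thus $E$ is minimal, and $\O(E)$ is simple because $E^0$ is not discrete. But $P=\{\infty\}$ is not open. So $\O(E)$ is stably finite, although there are two loops at $\infty$. This gives negative answers to Problems 3.1 and 3.5 of \cite{Ka4}.
\end{example}

\section{The non-simple case}

We write $\precsim$ for Cuntz subequivalence, and $\her(a)$ for the hereditary subalgebra generated by $a\ge0$. If $a$ is \emph{properly infinite}, meaning that $a\oplus a\precsim a$, then $b\precsim a$ for every positive $b$ in the ideal generated by $a$ \cite[Proposition 3.5]{KR1}. An algebra is \emph{weakly purely infinite} if there is an $N$ such that $a^{\oplus N}$ is properly infinite for all $a\ge0$, and purely infinite if $N=1$ works. It is \emph{locally purely infinite} if, whenever a positive element $b$ lies outside a primitive ideal $\fJ$, the algebra $\her(b)$ has a stable subalgebra not contained in $\fJ$. It is \emph{traceless} if its lower semicontinuous traces take only the values $0$ and $\infty$.

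We begin with the spaces. Let $Z_0,Y_0,Y_1,\dots$ be closed connected manifolds, possibly points. Set
\[ Z_{k+1}=Z_k\times Z_k\times Y_k \quad\text{and}\quad \Omega_k=Z_k\times[0,1]^{2^k}. \]
Thus $\Omega_{k+1}=\Omega_k\times\Omega_k\times Y_k$. Let $\sigma_1$ and $\sigma_2$ be the two projections onto $\Omega_k$. We call the coordinates in $[0,1]$ \emph{heights}. A continuous function $h\ge0$ on $\Omega_k$ is \emph{admissible} if its zero set is $Z_k\times\{0\}$. Given admissible functions $h_k$, define compact sets $M_0=\Omega_0$ and
\[ M_{k+1}=\big\{(x,y,u)\in M_k\times M_k\times Y_k: h_k(y)=\min\{h_k(x),1\}\big\}. \]
Put $X_k=M_k\setminus(Z_k\times\{0\})$. For $(x,y,u)\in M_{k+1}$, all heights of $x$ vanish if and only if all heights of $y$ do. So $\sigma_1$ and $\sigma_2$ restrict to proper maps $X_{k+1}\to X_k$.

The first lemma will rule out traces. The second says that, whatever the $h_k$ are, the spaces $X_k$ retain the topology of $Z_k$. It is in the spirit of the mountain climbing lemma.

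\begin{lemma}\label{L:doubling}
The functions $h_k$ can be chosen with the following property. Whenever $K\subset U\subset X_l$ with $K$ compact and $U$ open, there is a $k\ge l$ such that for all $x\in X_k$,
\begin{equation}\label{E:doubling}
 \#\{w:\sigma_w(x)\in K\}\le\#\{w:\sigma_w(x)\in U\setminus K\},
\end{equation}
where $w$ runs over the words of length $k-l$.
\end{lemma}

\begin{proof}
Fix $(K,U)$, and denote the left and right sides of \eqref{E:doubling} by $\kappa_k(x)$ and $\rho_k(x)$. Then $\kappa_{k+1}(x,y,u)=\kappa_k(x)+\kappa_k(y)$, and likewise for $\rho$. So once \eqref{E:doubling} holds, it holds at all later stages.

Suppose that $X_k$ has been constructed. The set $\{\kappa_k>0\}$ is compact, and it lies in the open subset $W=\{\kappa_k+\rho_k>0\}$ of $X_k$. By Urysohn's lemma, there is an admissible $h_k$ with $h_k>1$ on $\{\kappa_k>0\}$ and $h_k<1$ on $M_k\setminus W$. Let $(x,y,u)\in X_{k+1}$. As $h_k(y)\le1$, we have $\kappa_k(y)=0$. If $\kappa_k(x)>0$, then $h_k(y)=1$, so that $y\in W$ and $\rho_k(y)\ge1$. Therefore
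\[ \max(\kappa_{k+1}-\rho_{k+1})_+\le\big(\max(\kappa_k-\rho_k)_+-1\big)_+ .\]
Finitely many consecutive steps of this kind achieve \eqref{E:doubling}.

If $K\subset K'\subset U'\subset U$, then \eqref{E:doubling} for $(K',U')$ implies it for $(K,U)$. Since $X_l$ is second countable, countably many pairs suffice for each $l$. Treat them one at a time, in an order in which each pair comes after its space $X_l$ has been constructed.
\end{proof}

From now on the $h_k$ are chosen in this way. Let $\Lambda_k$ be the compact set of points of $X_k$ whose largest height is $1$. Cohomology has rational coefficients.

\begin{lemma}\label{L:Euler}
Let $k\ge1$, and let $D$ be a complex vector bundle over $Z_k$ with Euler class $e(D)\ne0$. Then every continuous section of the pullback of $D$ to $\Lambda_k$ has a zero.
\end{lemma}

\begin{proof}
Let $m=2^k$ and $S=\{t\in[0,1]^m:\max t_i=1\}$. Radial projection identifies $S$ with an $(m-1)$-simplex, whose boundary is $\partial S=\{t\in S:\min t_i=0\}$.

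Write $|x|$ for the sum of the heights of $x$. For $0\le s\le1$, the functions
\[ g_j^s=(1-s)h_j+s|\cdot| \quad\text{and}\quad \tilde g_j^s=(1-s)\min\{h_j,1\}+s|\cdot| \]
are admissible. Define $\Theta_j^s:\Omega_j\to\bR^{2^j-1}$ recursively, starting from the trivial map $\Theta^s_0$, by
\[ \Theta_{j+1}^s(x,y,u)=\big(\Theta_j^s(x),\ \Theta_j^s(y),\ g_j^s(y)-\tilde g_j^s(x)\big). \]
By induction, at a zero of $\Theta_j^s$ the heights are all zero or all positive. Hence $\Theta_k^s$ restricts to a homotopy of maps of pairs
\[ (Z_k\times S,\ Z_k\times\partial S)\longrightarrow(\bR^{m-1},\ \bR^{m-1}\setminus\{0\}). \]
Let $\theta\in H^{m-1}(Z_k\times S,Z_k\times\partial S)$ be the common pullback of a generator.

The map $\Theta_k^1$ is a linear function of the heights alone, with kernel spanned by $(1,\dots,1)$. So it is injective on $S$, and it vanishes at an interior point of $S$. It therefore has degree $\pm1$ there. Thus $\theta=1\times\theta_0$ for a generator $\theta_0$ of $H^{m-1}(S,\partial S)$. By the K\"unneth formula, $e(D)\smile\theta\ne0$.

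The zero set of $\Theta_k^0$ in $Z_k\times S$ is $\Lambda_k$. So $\theta$ comes from $H^*(Z_k\times S,O_1)$, where $O_1$ is the complement of $\Lambda_k$. A nowhere zero section over $\Lambda_k$ would extend to one over an open set $O_2\supset\Lambda_k$. Then the pullback of $e(D)$ would come from $H^*(Z_k\times S,O_2)$. So $e(D)\smile\theta$ would come from $H^*(Z_k\times S,O_1\cup O_2)=0$, a contradiction.
\end{proof}

We also need a well known fact about diagonal matrices.

\begin{lemma}\label{L:diagonal}
Let $a$ and $b$ be positive diagonal matrices over $\rC_0(X)$ with $\operatorname{rank}a(x)\le\operatorname{rank}b(x)$ for all $x$. Then $a\precsim b$.
\end{lemma}

\begin{proof}
For $f,g\ge0$, let $z=\left[\begin{smallmatrix}f&-fg^2\\ g&f^2g\end{smallmatrix}\right]$. At every point, $zz^*$ has the same range as $\diag(f,g)$, and $z^*z$ has the same range as $\diag(\max\{f,g\},\min\{f,g\})$. Positive matrices with the same pointwise ranges generate the same hereditary subalgebra. So these two diagonal matrices are Cuntz equivalent. Repeating this, we may suppose that the entries of $a$ and $b$ are in decreasing order. Then the hypothesis gives $a\in\her(b)$.
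\end{proof}

\begin{theorem}\label{T:nonsimple}
There is a surjective system $(X,\sigma_1,\sigma_2)$, with $X$ second countable, whose C*-envelope is traceless and locally purely infinite, but not weakly purely infinite.
\end{theorem}

\begin{proof}
Fix $N\ge1$. We construct a system whose envelope is traceless and locally purely infinite, and contains a positive element $a$ such that $a^{\oplus N}$ is not properly infinite. The disjoint union of these systems over $N$ proves the theorem, since its envelope is the direct sum of their envelopes.

Take $Z_0=\CP^N$, and let each $Y_k$ be a point. Let $\K$ be the compact operators on $\ell^2(\mathbb F_2^+)$, with matrix units $E_{v,w}$, and let $R_i\xi_w=\xi_{wi}$. Let $\fA$ be the inductive limit of the algebras $\fA_k=\rC_0(X_k,\K)$ under the maps
\[ \Phi(a)=R_1(a\circ\sigma_1)R_1^*+R_2(a\circ\sigma_2)R_2^*. \]

\emph{Step 1: $\fA$ is a C*-envelope.}
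Let $X_k'=\bigcap_j\bigcup_{|w|=j}\sigma_w(X_{k+j})$, a decreasing intersection of closed sets. By properness, $X_k'=\sigma_1(X_{k+1}')\cup\sigma_2(X_{k+1}')$. For $a\in\fA_k$, the norms $\|\Phi^j(a)\|$ decrease to $\|a|_{X_k'}\|$. So $\fA$ is also the limit of the algebras $\rC_0(X_k',\K)$. For $k<0$, let $X_k'$ be a copy of $X_0'$, and let both maps $X_{k+1}'\to X_k'$ be the identity. This defines a surjective system on $X=\bigsqcup_{k\in\bZ}X_k'$.

By \cite[Section 3]{DR}, its envelope is densely spanned by the elements $\ft_vf\ft_w^*$ with $f\in\rC_0(X)$. Here $\ft_1$ and $\ft_2$ are Cuntz isometries in the multiplier algebra, and $f\ft_i=\ft_i(f\circ\sigma_i)$. If $f,g\in\rC_0(X_k')$, then $f\ft_ug=0$ for every non-empty word $u$. Hence $f\otimes E_{v,w}\mapsto\ft_vf\ft_w^*$ embeds $\rC_0(X_k',\K)$ in the envelope. Since
\[ \ft_vf\ft_w^*=\sum_{i=1}^2\ft_{vi}(f\circ\sigma_i)\ft_{wi}^*, \]
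these subalgebras increase with $k$, and the inclusions are given by $\Phi$. Their union is dense, so $\cenv(\A(X,\sigma))\simeq\fA$.

\emph{Step 2: $\fA$ is locally purely infinite and traceless.}
Identify a function $g\ge0$ in $\rC_0(X_l)$ with the image of $g\otimes E_{\emptyset,\emptyset}$ in $\fA$. For $\delta>0$, let $g_\delta=\min\{g,(\delta-g)_+\}$. Apply Lemma~\ref{L:doubling} to $K=\{g\ge\delta\}$ and $U=\{g>0\}$, and then Lemma~\ref{L:diagonal}. We get $(g-\delta)_+\precsim g_\delta$ in $\fA$. These are orthogonal elements of $\her(g)$. So each positive element of $\her(g)$ is a limit of elements $x^*x$ with $x\in\her(g)$ and $x^*x\perp xx^*$. By Hjelmborg and R\o rdam \cite[Theorem 2.1 and Proposition 2.2]{HR}, a $\sigma$-unital algebra with this property is stable. Thus $\her(g)$ is stable.

Let $b\ge0$ lie outside a closed ideal $\fJ$ of $\fA$. Approximate $b$ within $\ep<\|b+\fJ\|/2$ by a positive element $b_0$ from some $\fA_l$. Then $b_1=(b_0-\ep)_+\notin\fJ$, and $b_1=y^*by$ for some $y$ by \cite[Lemma 2.2]{KR2}. For some word $w$, we have $z=b_1^{1/2}E_{w,\emptyset}\notin\fJ$. Now $z^*z$ is a function $g$ as above, and
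\[ \her(g)\simeq\her(zz^*)\subset\her(y^*by)\simeq\her(b^{1/2}yy^*b^{1/2})\subset\her(b). \]
The isomorphisms come from polar decompositions and preserve membership in $\fJ$. So $\her(b)$ has a stable subalgebra not contained in $\fJ$.

Suppose that a lower semicontinuous trace $\tau$ satisfied $0<\tau(b)<\infty$. For small $\ep>0$, it would be bounded and non-zero on $\her((b-\ep)_+)$. Taking $\fJ=\{x:\tau(x^*x)=0\}$ above, we would get a non-zero bounded trace on a stable algebra. So $\fA$ is traceless.

\emph{Step 3: the obstruction.}
Let $p\in\rC(\CP^N,\K)$ be a rank one projection onto the tautological line bundle $L$. On $X_0=\CP^N\times(0,1]$, let $a(z,t)=tp(z)$ and $b(z,t)=tE_{\emptyset,\emptyset}$. Regard $a'=a^{\oplus N}$ as an element of $\fA_0$. It is full in $\fA_0$. If it were properly infinite in $\fA$, then $b\precsim a'$ in $\fA$. So for some $k\ge1$ and $y\in\fA_k$,
\[ \|y^*\Phi^k(a')y-\Phi^k(b)\|<1/2. \]
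At $x\in\Lambda_k$ we have $\Phi^k(b)(x)=\sum_{|w|=k}t_wE_{w,w}$, where the $t_w$ are the heights of $x$. The vector $\eta(x)=\sum_{|w|=k}(t_w-\frac12)_+\xi_w$ is non-zero, and $\langle\Phi^k(b)\eta,\eta\rangle\ge\frac12\|\eta\|^2$. Therefore $\Phi^k(a')y\eta$ vanishes nowhere on $\Lambda_k$. It is a section of the pullback of the Cartesian product of $2^k$ copies of $L^{\oplus N}$. This product has non-zero Euler class, since $c_1(L)^N\ne0$. That contradicts Lemma~\ref{L:Euler}.
\end{proof}

\begin{remark}
Compactness of $X$ does not help. Extend the maps to the one point compactification. The new envelope is an extension of $\O_2$ by the old one. So it is still traceless, and it is not weakly purely infinite.
\end{remark}

Finally we twist the connecting maps by line bundles, as in \cite{V2}. A C*-algebra is \emph{nowhere scattered} if no quotient has a non-zero elementary ideal. Equivalently, the range of an irreducible representation never contains a non-zero compact operator. It has the \emph{Global Glimm Property} if for all $a\ge0$ and $\ep>0$, there is an $s\in\her(a)$ with $s^2=0$ such that $(a-\ep)_+$ lies in the ideal generated by $s$. The Global Glimm Problem asks whether the first property implies the second \cite{TV}.

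\begin{theorem}\label{T:Glimm}
There is a separable nuclear C*-algebra, an inductive limit of homogeneous algebras, which is nowhere scattered but does not have the Global Glimm Property.
\end{theorem}

\begin{proof}
Let $Z_0$ be a point, and let $Y_k=\CP^{2\cdot4^k}$ with tautological line bundle $L_k$. Define hermitian bundles $V_k$ over $Z_k$ by $V_0=\mathbb C$ and
\[ V_{k+1}=\sigma_1^*V_k\oplus(\sigma_2^*V_k\otimes L_k). \]
Thus $V_k$ is an orthogonal sum of $2^k$ line bundles. Let $\fB_k$ be the algebra of sections of $\End V_k$ over $X_k$ which vanish at infinity. Let $\fB$ be the inductive limit under the maps $b\mapsto(b\circ\sigma_1)\oplus((b\circ\sigma_2)\otimes1)$.

Let $\pi$ be an irreducible representation of $\fB$. Its kernel on $\fB_k$ consists of the sections vanishing on a closed set $F_k\subset X_k$. Proper maps are closed, so $F_l=\bigcup_{|w|=k-l}\sigma_w(F_k)$ for $k\ge l$. Suppose that $\pi(\fB)$ contains a non-zero compact operator. Approximating a positive one by $\pi(b_0)$ with $b_0\ge0$ in some $\fB_l$, and passing to $(b_0-\ep)_+$, we find one in $\pi(\fB_l)$. So the spectrum $F_l$ of $\pi(\fB_l)$ has an isolated point $x$. Take $K=\{x\}$ and an open set $U$ with $U\cap F_l=K$, and let $k$ be as in Lemma~\ref{L:doubling}. Write $x=\sigma_w(x')$ with $x'\in F_k$. By \eqref{E:doubling}, some $\sigma_v(x')\in F_l$ lies in $U\setminus K$, which is absurd. So $\fB$ is nowhere scattered.

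Let $D_k\subset\End V_k$ be the bundle of off-diagonal matrices with respect to the $2^k$ line bundles. With $H=\Hom(\sigma_1^*V_k,\sigma_2^*V_k)$, which has rank $4^k$, we have
\[ D_{k+1}\simeq\sigma_1^*D_k\oplus\sigma_2^*D_k\oplus(H\otimes L_k)\oplus(H\otimes L_k)^* .\]
Expand $e(D_{k+1})$ in powers of $c_1(L_k)$ with coefficients in $H^*(Z_k\times Z_k)$. The coefficient of the top power $c_1(L_k)^{2\cdot4^k}$ is $\pm e(D_k)\times e(D_k)$. Since $e(D_0)=1$, it follows that $e(D_k)\ne0$ for all $k$.

Let $a(t)=t$ in $\fB_0=\rC_0(0,1]$. Suppose that $s\in\fB$ satisfies $s^2=0$, and that $(a-\frac14)_+$ lies in the ideal generated by $s$. Then $\|a-\sum_j b_jsb_j'\|<1/2$ for finitely many $b_j,b_j'$ from some $\fB_l$. Let $C=1+\sum_j\|b_j\|\,\|b_j'\|$. Approximating $s$ and passing to a later stage $k\ge1$, we obtain $s_0\in\fB_k$ such that, in $\fB_k$,
\[ \Big\|a-\sum_jb_js_0b_j'\Big\|<\frac12 \quad\text{and}\quad \|s_0^2\|<\frac1{4C^2}. \]
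For $x\in\Lambda_k$ we have $\|a(x)\|=1$, and so $\|s_0(x)\|>1/(2C)$. By Lemma~\ref{L:Euler}, the off-diagonal part of $s_0$ vanishes at some $x\in\Lambda_k$. At this point $s_0(x)$ is normal, whence $\|s_0(x)^2\|=\|s_0(x)\|^2>1/(4C^2)$. This is a contradiction.
\end{proof}

The space in Theorem~\ref{T:nonsimple} is built from manifolds of unbounded dimension. We do not know whether a traceless C*-envelope must be purely infinite when $X$ is finite dimensional.

\end{document}
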